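\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathtools,esint}
\usepackage{geometry}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\varepsilon}
\newcommand{\g}{\mathfrak g}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cH}{\mathcal H^{m-2}}
\newcommand{\bu}{\mathbf u}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}

\begin{document}

\title{Windings and stochastic areas of Brownian motion on compact manifolds: a non-commutative Spitzer theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
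\maketitle

\begin{abstract}
We study the homotopy class of Brownian motion on a compact Riemannian manifold in the complement of a subanalytic set of codimension two, such as a knot or a complex hypersurface with arbitrary singularities. In every nilpotent quotient of the fundamental group we prove a limit theorem and a local limit theorem. The limit is an explicit L\'evy process on a graded group, in which L\'evy areas and Cauchy windings have the same degree. For an arbitrary quotient, we show that the heat kernel of the covering decays like that of a random walk with Cauchy jumps along the meridians, and we determine all recurrent Galois coverings. For the complement of a divisor in a projective manifold, the grading is given by the weight filtration of mixed Hodge theory and the Cauchy scales are intersection numbers. As an application, we obtain the joint limit law of the stochastic areas of Hermitian line bundles on every compact K\"ahler manifold.
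\end{abstract}

\tableofcontents

\section{Introduction}

A Brownian path never meets a set of codimension two, but it winds around it. The winding numbers are the abelian part of a richer functional, the class of the path in the fundamental group of the complement. In this paper we determine the long-time law of this class in all quotients of polynomial growth, on any compact manifold, and the decay of its return probability in all quotients. No symmetry is assumed, and the set may be singular.

\subsection*{Background and motivation}

The subject starts with two results on planar Brownian motion $B=(B_1,B_2)$. L\'evy \cite{Levy} found that the area $S(t)=\frac12\int_0^t(B_1\,dB_2-B_2\,dB_1)$ of a path issued from $0$ satisfies
\begin{equation}\label{levy}
\mathbb E\bigl[e^{i\xi S(1)}\mid B(1)=0\bigr]=\frac{\xi/2}{\sinh(\xi/2)} .
\end{equation}
Spitzer \cite{Spitzer} proved that the angle swept around a point, divided by $\frac12\log t$, has a Cauchy limit. Pitman and Yor \cite{PY} found the joint limit for several points.

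Analogues of both results are known on many homogeneous spaces; see \cite{BDW}. Recently Baudoin and Reber \cite{BR} treated the symplectic area on all Hermitian symmetric spaces of non-compact type and, in tube domains, the winding around the zero set of the Jordan determinant. They point out that the subject consists of families of examples and has no general theory. Indeed, the method used in these examples needs an autonomous radial diffusion, which a general metric does not provide.

We develop such a theory for compact manifolds. It replaces the radial diffusion by the fundamental group, and the laws of L\'evy and Spitzer appear in it as two components of one process.

\subsection*{The setting}

Let $M$ be a closed connected real-analytic manifold of dimension $m\ge2$, with a smooth Riemannian metric. Let $Z\subset M$ be a closed subanalytic set of dimension at most $m-2$, and put $U=M\setminus Z$. Real-analytic, complex-analytic and semialgebraic sets are subanalytic. The points near which $Z$ is an analytic submanifold of dimension $m-2$ form a set $Z_{\rm reg}$ with finitely many connected components $Z_j$, each of finite Hausdorff measure $\cH(Z_j)$.

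Let $\hat U\to U$ be a connected Galois covering, with group $\Gamma$ acting on the left. Thus $\Gamma$ is an arbitrary quotient of $\pi_1(U)$. A small loop around $Z_j$ defines the \emph{meridian} $\mu_j\in\Gamma$, up to conjugation and inversion. The Brownian motion $X(t)$ on $M$, with generator $\frac12\Delta$ and started in $U$, lifts to a process $\hat X(t)$ on $\hat U$. We denote its heat kernel by $\hat p_t$.

\subsection*{Main results}

\paragraph{The non-commutative Spitzer theorem.}
Suppose that $\Gamma$ is non-trivial, torsion-free and nilpotent. It is a lattice in a simply connected nilpotent Lie group, which we identify with its Lie algebra $\g$. Let $\g=W_1\supset W_2\supset\cdots$ be the smallest filtration such that $[W_k,W_l]\subset W_{k+l}$ and all meridians lie in $W_2$. Put
\[
\g_k=W_k/W_{k+1},\qquad Q=\sum_k k\dim\g_k .
\]
Identify $\g$ linearly with the graded Lie algebra $\bigoplus_k\g_k$, and let $\delta_\eps$ act by $\eps^k$ on $\g_k$. The dual of $\g_1$ is a space of harmonic one-forms on $M$, and so carries the mean-square norm. Let $(H_i)$ be an orthonormal basis of $\g_1$, and let $N_j\in\g_2$ be the class of $\mu_j$. On the graded group, consider the L\'evy process $\Xi$ with generator
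\[
\frac12\sum_i H_i^2-\sum_j\frac{\cH(Z_j)}{2\vol(M)}\,|N_j|,\qquad |N_j|=(-N_j^2)^{1/2}.
\]
It diffuses in degree one and makes Cauchy jumps in degree two. Our central result is Theorem~\ref{main}, which in this case reads as follows.

\begin{theorem*}
Let $\gamma(t)\in\Gamma$ index the translate of a fundamental domain that contains $\hat X(t)$. As $t\to\infty$, the process $(\delta_{1/\sqrt t}\,\gamma(st))_{s>0}$ converges to $\Xi$ in finite-dimensional distributions. Moreover, $\Xi(1)$ has a continuous density $q_1$ for the Haar measure of covolume one, $q_1(0)>0$, and for $x,y\in\hat U$,
\[
\sup_{\gamma\in\Gamma}\Bigl|\vol(M)\,t^{Q/2}\,\hat p_t(x,\gamma y)-q_1\bigl(\delta_{1/\sqrt t}\,\gamma\bigr)\Bigr|\longrightarrow0 .
\]
\end{theorem*}

Theorem~\ref{main} itself covers every infinite group $\Gamma$ of polynomial growth.

\paragraph{Arbitrary coverings.}
For any $\Gamma$, consider the random walk that jumps by generators at rate one and by $\mu_j^{\pm n}$ at rate $n^{-2}$. Let $\nu(t)$ be its return probability. Theorem~\ref{comparison} and Corollary~\ref{type} give:

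\begin{theorem*}
For $t\ge1$ one has $c_x\,\nu(Ct)\le\hat p_t(x,x)\le C\nu(t/C)$. Brownian motion on $\hat U$ is recurrent if and only if $\Gamma$ is finite, or virtually $\Z$, or virtually $\Z^2$ with all meridians of finite order.
\end{theorem*}

\paragraph{K\"ahler manifolds.}
If $Z$ is a divisor in a K\"ahler manifold $(M,\omega)$, the limit process depends on the metric only through the K\"ahler class. For projective $M$ and the maximal torsion-free nilpotent quotients of $\pi_1(U)$, the filtration $W$ is the weight filtration of the mixed Hodge structure (Theorem~\ref{weights}). In other words, \emph{a homotopy invariant of Hodge weight $k$ is measured on the scale $t^{k/2}$ along the Brownian path}.

The abelian case, applied to torus bundles, gives the limit law of stochastic areas. As in \cite{BR}, write $d^c=\frac1{2i}(\partial-\bar\partial)$. Theorem~\ref{area} contains the following statement.

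\begin{theorem*}
Let $(M,\omega)$ be a compact K\"ahler manifold of complex dimension $n$. Let $s_1,\dots,s_k$ be non-zero meromorphic sections of Hermitian holomorphic line bundles, with divisors $\sum_jm_{lj}D_j$, where the $D_j$ are distinct and irreducible. Then
\[
\Bigl(\frac1t\int_{X[0,t]}2d^c\log\|s_l\|\Bigr)_{l\le k}\Longrightarrow\Bigl(\sum_jm_{lj}\,\mathcal C_j\Bigr)_{l\le k},
\]
where the $\mathcal C_j$ are independent Cauchy variables with scales $\pi n\int_{D_j}\omega^{n-1}\big/\int_M\omega^n$.
\end{theorem*}

\subsection*{Comparison with existing literature}

For abelian groups, Cauchy limits were obtained on Riemann surfaces by Franchi \cite{Franchi} and Watanabe \cite{Watanabe}; see also \cite{GL} for modular surfaces. Windings around smooth submanifolds were studied in \cite{Franchi3,FL}. Cauchy limits for stochastic areas were found by explicit computation on projective spaces, Grassmannians and certain flag manifolds \cite{BW,BDW,BDKW,Kuijper}. Sauzedde \cite{Sauzedde} showed that the windings of planar Brownian motion around a dense Poisson cloud average to the L\'evy area plus a Cauchy variable. Corollary~\ref{lattice} is a periodic counterpart of that result, in local form. Lyons and McKean \cite{LM} and McKean and Sullivan \cite{MS} proved that the homology covering of the thrice-punctured sphere is transient. This is a special case of our recurrence criterion.

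When $Z$ is empty there are no jumps, and the theory is well developed. The comparison with a random walk and the recurrence criterion are in \cite{VSC,PSC}. Heat kernel asymptotics are due to Kotani and Sunada \cite{KS} for abelian coverings, to Alexopoulos \cite{Alex} for groups of polynomial growth, and to Katsuda \cite{Katsuda,Katsuda2} for nilpotent coverings. Geng and Iyer \cite{GI} treated abelian coverings of manifolds with boundary, where the limit is Gaussian, and single out non-abelian windings as a much harder question. To our knowledge, for coverings with meridians of infinite order, the non-abelian limit theorem is new already on surfaces, and the abelian one is new for general singular $Z$.

Several of our tools come from elsewhere. Weighted filtrations and limit theorems for long-range \emph{random walks} on nilpotent groups were developed by Saloff-Coste and Zheng \cite{SCZ} and by Chen, Kumagai, Saloff-Coste, Wang and Zheng \cite{CKSWZ}. Our appendix adapts the commutator argument of \cite{SCZ}. The comparison of spectral densities follows Gromov and Shubin \cite{GS}, and the use of correctors and of Mosco convergence \cite{Mosco} is standard in homogenization. The new step is the passage between $\hat U$ and $\Gamma$, with sharp constants, when $\hat U$ is incomplete and infinitely branched along a singular set. It rests on the extension operator of Section~\ref{sec:ext}.

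\subsection*{Organisation of the paper}

Section~2 constructs a partition of unity adapted to $Z$ and sets up the analysis on $\hat U$. Section~3 compares Brownian motion with the random walk. Section~4 proves the limit theorem and the recurrence criterion. Section~5 contains the applications to K\"ahler manifolds. Appendix~A proves two estimates on nilpotent groups.

\subsection*{Frequently used notations}

\begin{center}
\begin{tabular}{c|l}
Notation & Meaning\\ \hline
$\rho$, $\tau$ & distance to $Z$, and $\log(1/\rho)$\\
$\Lambda$, $Y$ & a subgroup of finite index in $\Gamma$, and $\Lambda\backslash\hat U$\\
$F$, $\kappa$ & a fundamental domain for $\Lambda$, with $x\in\kappa(x)F$\\
$\bu$, $\bar u$ & $\ell^2(\Lambda)$-valued form of a function $u$, and its discretization\\
$R_\lambda=e^{iA_\lambda}$ & right translation on $\ell^2(\Lambda)$\\
$\lambda_e$ & the meridians of $\Lambda$\\
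$\cE$, $\cD$, $\cQ$ & energies on $\hat U$, on $\Lambda$, and on the graded group\\
$\fint$ & mean value\\ \hline
\end{tabular}
\end{center}

The letters $c$ and $C$ denote positive constants that may change from line to line.

\section{Preliminaries on subanalytic sets and coverings}

This section contains all that we need about the singularities of $Z$. The main point is Lemma~\ref{partition}, which separates the local branches of $Z$ at a finite cost in energy.

\subsection{An adapted partition of unity}

Embed $M$ analytically in a Euclidean space, with diameter at most $1/e$. Let $\dist$ be the Euclidean distance, which is subanalytic and comparable to the Riemannian distance. Put $\rho=\dist(\cdot,Z)$ and $\tau=\log(1/\rho)\ge1$, with the convention $\dist(\cdot,\emptyset)=1/e$. We use the following facts.

\begin{itemize}
\item[(S1)] Subanalytic subsets of $M$ form a Boolean algebra. Each has finitely many components, and these are subanalytic. The set $Z_{\rm reg}$ is subanalytic and $\dim(Z\setminus Z_{\rm reg})\le m-3$. If $f,g\ge0$ are continuous subanalytic functions on $M$ with the same zeros, then $f\ge cg^N$ for some $N\ge1$. See \cite{BM}.
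\item[(S2)] There is a finite subanalytic triangulation of $M$ in which $Z$ is a subcomplex \cite{Hironaka}.
\item[(S3)] A subanalytic subset of $M$ of dimension at most $k$ is contained in finitely many Lipschitz graphs over $k$-planes \cite{Kurdyka}.
\item[(S4)] The set $U$ is a finite union of open subanalytic sets $U_b$, each homeomorphic to a ball, such that $\rho\le C\max_b\dist(\cdot,M\setminus U_b)$ \cite{Parusinski}.
\end{itemize}

By (S3) and the equality of Minkowski content and Hausdorff measure for closed rectifiable sets \cite[3.2.39]{Federer}, we have, for every compact $Z'\subset Z$,
\begin{equation}\label{mink}
\vol\{\rho\le r\}\le Cr^2,\qquad \limsup_{r\to0}r^{-2}\vol\{\dist(\cdot,Z')\le r\}\le C\,\cH(Z').
\end{equation}

Let $\Sigma$ be the $(m-3)$-skeleton of $Z$. Let $(O_a)$ be the finite open cover of $M\setminus\Sigma$ formed by the sets $U_b$ and the open stars of the $(m-2)$-simplices of $Z$. Put $\sigma=\max_a\dist(\cdot,M\setminus O_a)$.

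\begin{lemma}\label{partition}
Each $O_a\setminus Z$ is connected, and its fundamental group is trivial or generated by a meridian loop. There are locally Lipschitz partitions of unity $(\psi_b)$ and $(\chi_a)$ on $U$, subordinate to $(U_b)$ and $(O_a\setminus Z)$, such that
\[
|\nabla\psi_b|\le C/\rho,\qquad|\nabla\chi_a|\le C/\sigma .
\]
Moreover $\tau/\sigma\in L^2(M)$.
\end{lemma}

\begin{proof}
The link of an $(m-2)$-simplex in a triangulated $m$-manifold is a circle. The open star of such a simplex of $Z$ meets $Z$ only in the open simplex, so the complement of $Z$ in the star has the homotopy type of a circle. A generating loop can be shrunk into any neighbourhood of a point of the open simplex lying in $Z_{\rm reg}$. Hence the meridian loop at that point generates.

With $d_a=\dist(\cdot,M\setminus O_a)$, take $\chi_a=(d_a-\sigma/2)_+/\sum_{a'}(d_{a'}-\sigma/2)_+$. The denominator is at least $\sigma/2$, which gives the gradient bound. The same formula for the cover $(U_b)$ defines $\psi_b$, and its gradient bound follows from (S4).

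By \eqref{mink}, $\tau\in L^p$ for all $p<\infty$. It remains to show that $1/\sigma\in L^p$ for some $p>2$. This is clear if $\Sigma=\emptyset$. Otherwise (S4) and (S1) give $\sigma\ge c\rho$ and $\sigma\ge c\dist(\cdot,\Sigma)^N$. A point with $\sigma\le r$ is therefore within $Cr$ of $Z$ and within $R=Cr^{1/N}$ of $\Sigma$. By (S3), the $2R$-neighbourhood of $\Sigma$ is covered by $CR^{3-m}$ balls of radius $R$, and the part of $Z$ in each of them by $C(R/r)^{m-2}$ balls of radius $r$. Thus $\vol\{\sigma\le r\}\le Cr^{2+1/N}$, and the claim follows.
\end{proof}

\subsection{Functions on the covering}

The functions $\zeta_n=\min(1,(2-\tau/n)_+)$ have compact support in $U$ and increase to $1$. By \eqref{mink}, $\int|\nabla\zeta_n|^2\le C/n$. Hence $Z$ is polar and $\hat X$ has infinite lifetime. Its Dirichlet form is $\frac12\cE$, where
\[
\cE(u)=\int_{\hat U}|\nabla u|^2,\qquad u\in H^1_0(\hat U).
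\]
The sum $\sum_{\gamma}\hat p_t(x,\gamma y)$ is the heat kernel $p_t$ of $M$.

Fix a subgroup $\Lambda$ of finite index in $\Gamma$, and let $Y=\Lambda\backslash\hat U$, a finite covering of $U$. On a first reading one may take $\Lambda=\Gamma$ and $Y=U$. By (S2), $\Lambda$ has a finite generating set $\mathcal S$. Define $R_\lambda v(\lambda')=v(\lambda'\lambda)$ on $\ell^2(\Lambda)$. A function $u\in L^2(\hat U)$ corresponds to the equivariant map
\[
\bu(x)=(u(\lambda x))_{\lambda\in\Lambda}\in\ell^2(\Lambda),\qquad \bu(\lambda x)=R_\lambda\bu(x),
\]
and we pass freely from one to the other. We have $\|u\|^2=\int_Y\|\bu\|^2$ and $\cE(u)=\int_Y\|\nabla\bu\|^2$. Multiplication by $\zeta_n$ shows that a function of finite energy with $\|\bu\|$ bounded belongs to $H_0^1(\hat U)$.

Fix a small ball $B_0\subset\hat U$ and put $\bar u=\fint_{B_0}\bu\in\ell^2(\Lambda)$. Apply the Poincar\'e inequality to each coordinate of $\bu$, on a smooth connected relatively compact domain. For compact $K\subset\hat U$ and $\lambda\in\Lambda$, this gives
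\begin{equation}\label{poincare}
\int_K\|\bu-\bar u\|^2\le C_K\,\cE(u),\qquad\|R_\lambda\bar u-\bar u\|^2\le C_\lambda\,\cE(u).
\end{equation}
For $u\in H_0^1(\hat U)$, the $\ell^2$ norm of $u$ on the fibres of $\hat U\to U$ is a function in $H^1(M)$ with energy at most $\cE(u)$. The Sobolev and H\"older inequalities on $M$ therefore give
\begin{equation}\label{small}
\int_{Y\cap\{\rho<r\}}\|\bu\|^2\le Cr^{c}\bigl(\|u\|^2+\cE(u)\bigr).
\end{equation}

A \emph{sheet} is the image of a continuous section of $\hat U\to U$ over a connected subset of $U$ that is subanalytic in $M$. A subset of $\hat U$ is \emph{tame} if it lies in a finite union of sheets. Two sections differ by a constant element of $\Gamma$ on each component of their common domain. Hence, by (S1),
\begin{equation}\label{tame}
\text{if $T$ and $T'$ are tame, then $\{\gamma\in\Gamma:\gamma T\cap T'\neq\emptyset\}$ is finite.}
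\end{equation}
Partition $U$ into Borel subsets of the supports of the $\psi_b$, lift these by sections over the $U_b$, and translate by coset representatives of $\Lambda$. We obtain a tame fundamental domain $F$ for $\Lambda$, whose part above any compact subset of $U$ is relatively compact. Define $\kappa:\hat U\to\Lambda$ by $x\in\kappa(x)F$.

\subsection{Meridians and tubes}

Let $e$ range over the finitely many pairs formed by an index $j=j(e)$ and a double coset $\Lambda\gamma\langle\mu_j\rangle$. For each pair fix a representative $\gamma$, and put $\lambda_e=\gamma\mu_j^{k_e}\gamma^{-1}$, where $k_e\ge1$ is minimal such that $\lambda_e\in\Lambda$. If $\Lambda=\Gamma$, we take the $\lambda_e$ to be the $\mu_j$.

A \emph{tube} is a set $B\times\{r<r_0\}$ in analytic coordinates $(y,re^{i\theta})$ defined near its closure, where the base $B\subset\R^{m-2}$ is an open cube and $Z=\{r=0\}$. It is \emph{$\eta$-flat} if Euclidean and Riemannian Dirichlet integrals in the tube agree up to a factor $\sqrt{1+\eta}$, and likewise for $(m-2)$-volumes. Each point of $Z_{\rm reg}$ has a chart in which all tubes are $\eta$-flat. Filling such charts successively with cubes, we obtain:
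\begin{itemize}
\item[(T)] For every $\eta>0$ there are finitely many $\eta$-flat tubes, with disjoint closures and arbitrarily small radius $r_0$, whose bases cover $Z$ up to a set of $\cH$-measure at most $\eta$.
\end{itemize}

The preimage in $Y$ of a tube with base in $Z_j$ has one component for each $e$ with $j(e)=j$. We call it the \emph{branch} of type $e$. On its universal covering we use the coordinates
\[
y\in B,\qquad s=\frac{\log(r_0/r)}{2\pi k_e}>0,\qquad\vartheta=\frac{\theta}{2\pi k_e}\in\R .
\]
We choose the lift to $\hat U$ and the sign of $\theta$ so that $\vartheta\mapsto\vartheta+1$ is the action of $\lambda_e$. By conformal invariance in the normal plane, the Euclidean energy of $\bu$ on the branch in the normal directions is
\begin{equation}\label{normal}
\int_B\int_0^\infty\int_0^1\bigl(\|\partial_s\bu\|^2+\|\partial_\vartheta\bu\|^2\bigr)\,d\vartheta\,ds\,dy .
\end{equation}

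\section{Brownian motion and the Cauchy walk}

In this section the group is arbitrary. We transfer functions between $\hat U$ and $\Lambda$ with control of the energy, and deduce Theorem~\ref{comparison}. The local estimates are proved with the sharp constants needed in Section~4.

\subsection{Definition and first properties}

The \emph{Cauchy walk} on $\Lambda$ is the continuous-time random walk with Dirichlet form
\[
\cD(v)=\sum_{g\in\mathcal S}\|R_gv-v\|^2+\sum_e\sum_{n\ge1}\frac{\|R_{\lambda_e}^nv-v\|^2}{n^2}=\langle Lv,v\rangle .
\]
Its return probability is $\nu(t)=\langle e^{-tL}\mathbf 1_{\{1\}},\mathbf 1_{\{1\}}\rangle$.

Using the spectral theorem, write $R_\lambda=e^{iA_\lambda}$ with $-\pi\le A_\lambda\le\pi$. Put $J_\lambda(v)=\langle|A_\lambda|v,v\rangle$, and abbreviate $A_e=A_{\lambda_e}$ and $J_e=J_{\lambda_e}$. For $|a|\le\pi$ one has $\frac1\pi\sum_{n\ge1}n^{-2}|e^{ina}-1|^2=|a|-a^2/2\pi$. Hence
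\begin{equation}\label{fourier}
J_e(v)=\frac1\pi\sum_{n\ge1}\frac{\|R^n_{\lambda_e}v-v\|^2}{n^2}+\frac{\|A_ev\|^2}{2\pi},\qquad
\|R_\lambda v-v\|\le\|A_\lambda v\|\le\frac\pi2\|R_\lambda v-v\| .
\end{equation}
In particular, the inner sum in $\cD(v)$ is comparable to $J_e(v)$.

\begin{lemma}\label{lower}
Let $V$ be the branch of type $e$ of an $\eta$-flat tube with base $B$. For every $u\in H_0^1(\hat U)$ there is $w\in\ell^2(\Lambda)$ such that
\[
\|w-\bar u\|^2\le C_V\,\cE(u),\qquad\cH(B)\,J_e(w)\le(1+\eta)\int_V\|\nabla\bu\|^2 .
\]
Consequently $\cD(\bar u)\le C\cE(u)$.
\end{lemma}

\begin{proof}
Put $\mathbf w(y,s)=\int_0^1e^{-i\vartheta A_e}\bu(y,s,\vartheta)\,d\vartheta$, and let $w$ be the mean of $\mathbf w$ over $B\times[0,1]$. The first inequality follows from \eqref{poincare} and \eqref{fourier}, because $\|e^{-i\vartheta A_e}\bar u-\bar u\|\le\|A_e\bar u\|$ for $0\le\vartheta\le1$.

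For the second we may assume $u\in C_c^\infty(\hat U)$, so that $\mathbf w$ vanishes for large $s$. The integrand defining $\mathbf w$ is $1$-periodic in $\vartheta$, so $\int_0^1e^{-i\vartheta A_e}\partial_\vartheta\bu\,d\vartheta=iA_e\mathbf w$. Thus
\[
\int_0^1\bigl(\|\partial_s\bu\|^2+\|\partial_\vartheta\bu\|^2\bigr)d\vartheta\ge\|\partial_s\mathbf w\|^2+\|A_e\mathbf w\|^2\ge-\partial_sJ_e(\mathbf w).
\]
Integrate over $s\ge s_0$ and average over $(y,s_0)\in B\times[0,1]$. The second inequality follows from \eqref{normal} and the convexity of $J_e$.

Finally, $J_e(\bar u)\le2J_e(w)+2\pi\|w-\bar u\|^2\le C\cE(u)$. Together with \eqref{poincare}, this bounds $\cD(\bar u)$.
\end{proof}

\subsection{The extension operator}\label{sec:ext}

A \emph{cell} is a component of the preimage in $Y$ of some $O_a\setminus Z$. There are finitely many cells. A \emph{patch} is a cell or a branch. We first extend a vector $v\in\ell^2(\Lambda)$ over one patch.

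\begin{lemma}\label{local}
Let $V$ be a patch. There exist an element $\lambda_V$, equal to $1$ or to some $\lambda_e$, and, on the preimage of $V$ in $\hat U$, an equivariant Borel map $\kappa_V$ to $\Lambda$ and locally Lipschitz equivariant maps $E_Vv$ to $\ell^2(\Lambda)$. The map $v\mapsto E_Vv$ is linear and commutes with left translations. Writing $A=A_{\lambda_V}$, the following hold.
\begin{enumerate}
\item[(i)] The map $\kappa_V$ takes finitely many values on $F$, and the coset $\kappa_V\langle\lambda_V\rangle$ is locally constant.
\item[(ii)] Pointwise, $\|E_Vv\|\le\|v\|$, $\ \|E_Vv-R_{\kappa_V}v\|\le C\tau\|Av\|$ and $\|\nabla E_Vv\|\le C\rho^{-1}\|Av\|$.
\item[(iii)] If $V$ is the branch of type $e$ of an $\eta$-flat tube with base $B$, then
\[
\int_V\|\nabla E_Vv\|^2\le(1+\eta)\,\cH(B)\,J_e(v).
\]
\item[(iv)] Let $V$ be a cell and $n\ge1$ an integer. If a Borel set $\mathcal N\subset V$ satisfies $\vol(\mathcal N\cap\{\rho\le r\})\le\beta r^2$ for $r\le e^{-n}$, then
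\[
\int_{\mathcal N}\|\nabla E_Vv\|^2\le C\beta\,J_{\lambda_V}(v)+Ce^{2n}\|Av\|^2 .
\]
\end{enumerate}
The constants $C$ depend only on $V$.
\end{lemma}

\begin{proof}
It suffices to define the maps on one component $\hat V$ of the preimage of $V$, equivariantly for its stabilizer in $\Lambda$.

\smallskip\noindent\textbf{Step 1: Branches.}
Take $\lambda_V=\lambda_e$, $\kappa_V=\lambda_e^{\lfloor\vartheta\rfloor}$ and $E_Vv=e^{i\vartheta A-s|A|}v$. The set $\{0\le\vartheta<1\}$ is covered by finitely many sheets above half-tubes, so (i) follows from \eqref{tame}. Property (ii) holds because $r$ is comparable to $\rho$. The map $E_Vv$ does not depend on $y$, and
\begin{equation}\label{poisson}
2\int_0^\infty\|Ae^{-s|A|}v\|^2\,ds=\langle|A|v,v\rangle .
\end{equation}
With \eqref{normal}, this gives (iii).

\smallskip\noindent\textbf{Step 2: Cells.}
Let $V$ lie above $O_a\setminus Z$. By Lemma~\ref{partition}, we can choose $\hat V$ with stabilizer $\langle\lambda_V\rangle$, where $\lambda_V$ is $1$ or some $\lambda_e$. The covering $\hat U\to U$ is trivial over $U_b$. So the part of $\hat V$ above $U_b$ is a disjoint union of sheets lying over the components of $U_b\cap O_a$. The group $\langle\lambda_V\rangle$ permutes these sheets freely, with finitely many orbits. Choose one sheet in each orbit, and let $\kappa_b$ be the equivariant map equal to $1$ on the chosen sheets. It is locally constant.

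Let $\kappa_V(x)=\kappa_b(x)$ for the first index $b$ for which this is defined. By \eqref{tame}, property (i) holds, and $\kappa_b=\kappa_V\lambda_V^{n_b}$ with integers $|n_b|\le C$. Define
\[
E_Vv=\sum_b\psi_b\,R_{\kappa_b}\,e^{-\tau|A|}v .
\]
The first two bounds in (ii) are immediate. Since $\sum_b\nabla\psi_b=0$,
\[
\nabla E_Vv=\sum_b\nabla\psi_b\otimes R_{\kappa_V}\bigl(R_{\lambda_V}^{n_b}-1\bigr)e^{-\tau|A|}v-\nabla\tau\otimes\sum_b\psi_bR_{\kappa_b}|A|e^{-\tau|A|}v .
\]
Therefore $\|\nabla E_Vv\|\le C\rho^{-1}\|Ae^{-\tau|A|}v\|$, which completes (ii). For an integer $l\ge n$, the set $\mathcal N\cap\{l\le\tau<l+1\}$ contributes at most $C\beta\|Ae^{-l|A|}v\|^2$ to the energy. By \eqref{poisson}, these terms sum to at most $C\beta J_{\lambda_V}(v)$. On $\{\tau<n\}$ we use (ii). This proves (iv).
\end{proof}

Let $(\chi_V)$ be a locally Lipschitz partition of unity on $Y$, subordinate to finitely many patches, with $|\nabla\chi_V|\le C/\sigma$. Unless stated otherwise, we take the one on the cells obtained by lifting $(\chi_a)$. Define
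\[
Ev=\sum_V\chi_V\,E_Vv .
\]
Since $\sum_V\nabla\chi_V=0$, we have
\begin{equation}\label{gradE}
\nabla Ev=\sum_V\chi_V\nabla E_Vv+\sum_V\nabla\chi_V\otimes(E_Vv-v).
\end{equation}
On $F$, properties (i) and (ii) give $\|E_Vv-v\|\le C\tau\,\cD(v)^{1/2}$. We bound the first sum by (iii), (iv) and \eqref{mink}, and the second by using $\tau/\sigma\in L^2$. Since also $\|Ev\|\le\|v\|$ pointwise, we obtain $Ev\in H_0^1(\hat U)$ and
\begin{equation}\label{upper}
\cE(Ev)+\int_F\|Ev-v\|^2\le C\,\cD(v).
\end{equation}

\subsection{Return probabilities}

\begin{theorem}\label{comparison}
There is a constant $C$, and for every $x\in\hat U$ a constant $c_x>0$, such that
\[
c_x\,\nu(Ct)\le\hat p_t(x,x)\le C\,\nu(t/C),\qquad t\ge1 .
\]
\end{theorem}

\begin{proof}
\textbf{Step 1: Spectral densities.}
Let $n_{\cE}(s)$ and $n_{\cD}(s)$ be the von Neumann $\Lambda$-dimensions of the spectral subspaces of $-\Delta$ and $L$ for $[0,s]$. A bounded equivariant injection between two such spaces implies the corresponding inequality of dimensions \cite[Chapter~1]{Luck}.

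By \eqref{poincare} and \eqref{small}, $\|u\|^2\le C\|\bar u\|^2+C\cE(u)$. Let $u\ne0$ lie in the spectral subspace for $[0,s]$, where $s\le s_0$ and $s_0$ is small. Then $\|u\|^2\le2C\|\bar u\|^2$, and Lemma~\ref{lower} gives $\cD(\bar u)\le C's\|\bar u\|^2$. The projection of $\bar u$ on the spectral subspace of $L$ for $[0,C's]$ is therefore non-zero. The same argument applies to $E$, by \eqref{upper}. Hence
\begin{equation}\label{density}
n_{\cE}(s)\le n_{\cD}(Cs),\qquad n_{\cD}(s)\le n_{\cE}(Cs),\qquad s\le s_0 .
\end{equation}

\smallskip\noindent\textbf{Step 2: Traces.}
The trace $\Theta(t)=\int_Y\hat p_t(y,y)\,dy$ is finite, since $\hat p_t\le p_t$. We have $\Theta(t)=\int e^{-ts/2}dn_{\cE}(s)$ and $\nu(t)=\int e^{-ts}dn_{\cD}(s)$. Split these integrals at $s_0$ and use \eqref{density}. For $t\ge1$ we get
\[
\Theta(t)\le\nu(ct)+Ce^{-ct},\qquad\nu(t)\le\Theta(ct)+e^{-ct}.
\]
Both $\Theta$ and $\nu$ are non-increasing and bounded below by an exponential. After decreasing $c$, we conclude that $\Theta(t)\le C\nu(ct)$ and $\nu(t)\le C\Theta(ct)$.

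\smallskip\noindent\textbf{Step 3: Pointwise bounds.}
It is enough to consider $t\ge3$. The function $\hat p_t(y,y)$ is $\Gamma$-invariant, and $2\hat p_t(y,z)\le\hat p_t(y,y)+\hat p_t(z,z)$. The semigroup property then gives
\[
\hat p_t(x,x)\le\int_Mp_1(x,y)\,\hat p_{t-2}(y,y)\,dy\le C\Theta(t-2)\le C\Theta(t),
\]
where the last step uses the log-convexity of $\Theta$. This proves the upper bound. It also shows that, for a fixed small $r$, the set $\{\rho\ge r\}$ carries at least half of the integral $\Theta(t)$. For $y$ in the relatively compact set $F\cap\{\rho\ge r\}$, two applications of the local parabolic Harnack inequality give $\hat p_t(y,y)\le C_x\hat p_{t+2}(x,x)\le C_x\hat p_t(x,x)$. The lower bound follows.
\end{proof}

\section{The non-commutative Spitzer theorem}

We now assume that $\Lambda$ is non-trivial, torsion-free and nilpotent. By Gromov's theorem \cite{Gromov}, such a subgroup of finite index exists whenever $\Gamma$ is infinite and of polynomial growth. We define the limit process, prove convergence of the Dirichlet forms, and deduce Theorem~\ref{main}.

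\subsection{The limit process}

The group $\Lambda$ is a cocompact lattice in a simply connected nilpotent Lie group $G$. We identify $G$ with its Lie algebra $\g$ by the exponential map, and normalize Lebesgue measure so that $\Lambda$ has covolume one. Give weight one to the elements of $\mathcal S$ and weight two to the $\lambda_e$. Let $W_k$ be the span of those letters and iterated brackets of letters whose total weight is at least $k$. This is the smallest filtration with $W_1=\g$, $[W_k,W_l]\subset W_{k+l}$ and $\lambda_e\in W_2$.

Put $\g_k=W_k/W_{k+1}$ and $Q=\sum_kk\dim\g_k$. Choose complements to identify $\g$ with $\bigoplus_k\g_k$, and let $\delta_\eps$ act by $\eps^k$ on $\g_k$. By the Baker--Campbell--Hausdorff formula, the product
\[
g*_\eps h=\delta_\eps\bigl(\delta_\eps^{-1}g\cdot\delta_\eps^{-1}h\bigr)
\]
is polynomial in $(\eps,g,h)$. Its value $*$ at $\eps=0$ is the group law of the graded Lie algebra. All these products have Lebesgue measure as Haar measure and $-g$ as the inverse of $g$. Elements of $\g$ act as left-invariant vector fields for $*$.

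Let $N_e\in\g_2$ be the class of $\lambda_e$. Let $[\lambda]\in\g_1$ be the class of $\lambda\in\Lambda$. The map $\lambda\mapsto[\lambda]$ is a homomorphism that vanishes on the $\lambda_e$ and whose image spans $\g_1$. It therefore embeds $\g_1^*$ in $H^1(Y;\R)$.

By Lemma~\ref{local}(i), $[\kappa_V]$ is locally constant. The map $\varphi=\sum_V\chi_V[\kappa_V]$ from $\hat U$ to $\g_1$ thus satisfies
\[
\varphi(\lambda x)=[\lambda]+\varphi(x),\qquad d\varphi=\sum_Vd\chi_V\otimes[\kappa_V],\qquad|d\varphi|\le C/\sigma .
\]
So each $\xi\in\g_1^*$ has a square-integrable representative $\xi(d\varphi)$. Let $\omega_\xi$ be its projection on the orthogonal complement of the closed subspace $\mathcal G$ of exact $L^2$ forms on $Y$. This is the representative of least norm. Choose a basis $(\xi_i)$ of $\g_1^*$ for which the forms $\omega_i=\omega_{\xi_i}$ are orthonormal for $(\alpha,\beta)=\fint_Y\langle\alpha,\beta\rangle$. Let $(H_i)$ be the dual basis of $\g_1$, and put $\alpha_i=\xi_i(d\varphi)$.

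We need two density statements. First, $dC_c^\infty(Y)$ is dense in $\mathcal G$: truncate a primitive, multiply it by $\zeta_n$, and smooth. Second, the compactly supported smooth co-closed forms are dense in $\mathcal G^\perp$, because a form orthogonal to all of them is exact by de Rham's theorem.

\begin{remark}\label{harmonic}
If $\Lambda=\Gamma$, the cut-offs $\zeta_n$ show that $\omega_\xi$ is closed on $M$ in the sense of distributions. It is also orthogonal to $dC^\infty(M)$, so it is a harmonic form on $M$. This gives the description used in the introduction.
\end{remark}

For $f\in L^2(\g)$, define, with values in $[0,\infty]$,
\[
\cJ_e(f)=\frac1\pi\int_0^\infty\|f(\cdot*sN_e)-f\|^2\,\frac{ds}{s^2},\qquad
\cQ(f)=\frac12\sum_i\|H_if\|^2+\sum_ec_e\,\cJ_e(f),
\]
where
\begin{equation}\label{ce}
c_e=\frac{\cH(Z_{j(e)})}{2\vol(Y)} .
\end{equation}
This is a Dirichlet form, with generator $\frac12\sum_iH_i^2-\sum_ec_e|N_e|$. The space $C_c^\infty(\g)$ is a core. Indeed, let $\chi\in C_c^\infty(\g)$ equal $1$ near $0$, and put $\chi_R=\chi\circ\delta_{1/R}$. Then $|H_i\chi_R|\le C/R$ and $|\chi_R(\cdot*sN_e)-\chi_R|\le C\min(1,s/R^2)$. It follows that $\chi_Rf\to f$ in the form norm whenever $\cQ(f)<\infty$. One then mollifies by left convolution.

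The semigroup $P_s$ of $\cQ$ commutes with left translations. It is thus given by convolution with symmetric measures of mass $e^{-as}$, for some $a\ge0$. The generator is homogeneous of degree two under dilations, so $a=0$. We denote by $\Xi$ the associated L\'evy process on $(\g,*)$, started at $0$.

\subsection{Convergence of the Dirichlet forms}

We first realize all the forms on one Hilbert space. Let $F_G$ be a bounded Borel fundamental domain for $\Lambda$ in $G$. With normalized measures, $F$ and $F_G$ are standard non-atomic probability spaces. Choose a measure isomorphism between them, and extend it equivariantly to $\iota:\hat U\to G$. For $0<\eps\le1$, we identify functions on $\hat U$ with functions on $\g$ by means of $\delta_\eps\circ\iota$. A vector $v\in\ell^2(\Lambda)$ is identified with $v\circ\kappa$, that is, with the step function equal to $v(\lambda)$ on $\delta_\eps(\lambda F_G)$.

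The norm of $v$ in $L^2(\g)$ is then $\|v\|_\eps=\eps^{Q/2}\|v\|$, and the squared norm of $u$ is $\fint_Y\|\bu\|_\eps^2$. The semigroup $P_s^\eps$ of $\hat X(s/\eps^2)$ has Dirichlet form
\[
\cQ_\eps(u)=\frac1{2\eps^2}\fint_Y\|\nabla\bu\|_\eps^2 .
\]
For $f\in C_c^\infty(\g)$, put $f_\eps(\lambda)=f(\delta_\eps\lambda)$. Error terms with values in $\ell^2(\Lambda)$ are measured in $\|\cdot\|_\eps$.

\begin{lemma}\label{discrete}
Let $\eps\to0$.
\begin{enumerate}
\item[(i)] For $f\in C_c^\infty(\g)$ and fixed $\lambda\in\Lambda$, one has $R_\lambda f_\eps=f_\eps+\eps([\lambda]f)_\eps+O(\eps^2)$. In particular $A_ef_\eps=O(\eps^2)$.
\item[(ii)] For $f\in C_c^\infty(\g)$, one has $\eps^{Q-2}J_e(f_\eps)\to\cJ_e(f)$.
\item[(iii)] If $w_\eps\in\ell^2(\Lambda)$ converges weakly to $f$ in $L^2(\g)$, then $\liminf\eps^{Q-2}J_e(w_\eps)\ge\cJ_e(f)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $f\in C_c^\infty(\g)$ we have $R_\lambda f_\eps(\lambda')=f(\delta_\eps\lambda'*_\eps\delta_\eps\lambda)$. The product is polynomial and $g*_\eps0=g$. Since $\delta_\eps\lambda=\eps[\lambda]+O(\eps^2)$, Taylor's formula and \eqref{fourier} give (i). The same expression shows that $\|R_\lambda f_\eps-f_\eps\|_\eps\le C\min(1,\|\delta_\eps\lambda\|)$ for all $\lambda$. It also shows that $R_{\lambda_\eps}f_\eps\to f(\cdot*g)$, uniformly and in $L^2(\g)$, whenever $\delta_\eps\lambda_\eps\to g$.

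Let $n(s)=\lceil s/\eps^2\rceil$. Then $\delta_\eps(\lambda_e^{n(s)})\to sN_e$, and \eqref{fourier} becomes
\[
\eps^{Q-2}J_e(w)=\frac1\pi\int_0^\infty\frac{\|R_{\lambda_e}^{n(s)}w-w\|_\eps^2}{(\eps^2n(s))^2}\,ds+\frac{\|A_ew\|_\eps^2}{2\pi\eps^2}.
\]
For $w=f_\eps$, the integrand is at most $C\min(1,s^{-2})$ and the last term tends to zero. Dominated convergence gives (ii). In (iii), pairing with $\phi_\eps$ for $\phi\in C_c^\infty(\g)$ shows that $R_{\lambda_e}^{n(s)}w_\eps$ converges weakly to $f(\cdot*sN_e)$. We conclude by the weak lower semicontinuity of the norm and Fatou's lemma.
\end{proof}

Insert Lemma~\ref{discrete}(i) into Lemma~\ref{local}(ii) and \eqref{gradE}. We obtain, pointwise on $F$,
\begin{equation}\label{expansion}
Ef_\eps=f_\eps+O(\eps\tau),\qquad
\frac1\eps\nabla Ef_\eps=\sum_i\alpha_i\otimes(H_if)_\eps+\mathbf m_\eps+O\Bigl(\frac{\eps\tau}\sigma\Bigr),
\end{equation}
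where
\[
\mathbf m_\eps=\frac1\eps\sum_V\chi_V\nabla E_Vf_\eps=O\Bigl(\frac\eps\rho\Bigr).
\]
The term $\mathbf m_\eps$ tends to zero at each point, but its energy does not. This energy concentrates on $Z$ and produces the jumps.

\begin{proposition}\label{mosco}
For every $s>0$, $P_s^\eps\to P_s$ strongly on $L^2(\g)$ as $\eps\to0$.
\end{proposition}

\begin{proof}
By Mosco's theorem \cite[Theorem~2.4.1 and Corollary~2.6.1]{Mosco}, it suffices to prove two statements for real functions, along any sequence $\eps\to0$.
\begin{enumerate}
\item[(a)] If $u_\eps\to f$ weakly, then $\liminf\cQ_\eps(u_\eps)\ge\cQ(f)$.
\item[(b)] Every $f$ is a strong limit of functions $u_\eps$ with $\limsup\cQ_\eps(u_\eps)\le\cQ(f)$.
\end{enumerate}

\noindent\textbf{Step 1: The lower bound away from $Z$.}
To prove (a), we may assume that $\cQ_\eps(u_\eps)$ is bounded. By \eqref{poincare} and \eqref{small},
\[
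\fint_F\|\bu_\eps-\bar u_\eps\|_\eps^2\le C_r\eps^2+Cr^c\qquad\text{for every small }r>0 .
\]
Hence the left side tends to zero, and $\bar u_\eps\to f$ weakly.

Let $\beta_i$ be smooth co-closed one-forms supported in a compact set $K\subset Y$, and let $\phi_i\in C_c^\infty(\g)$. Put $\mathbf b_\eps=\sum_i\beta_i\otimes E(\phi_i)_\eps$. The differential of the function $\langle\bu_\eps,E(\phi_i)_\eps\rangle_\eps$ on $Y$ is orthogonal to $\beta_i$. So \eqref{expansion} gives
\begin{align*}
\frac1\eps\fint_Y\langle\nabla\bu_\eps,\mathbf b_\eps\rangle_\eps&\longrightarrow-\sum_{i,l}(\beta_i,\alpha_l)\langle f,H_l\phi_i\rangle,\\
\fint_Y\|\mathbf b_\eps\|_\eps^2&\longrightarrow\sum_{i,l}(\beta_i,\beta_l)\langle\phi_i,\phi_l\rangle .
\end{align*}
From $\frac12\|a\|^2\ge\langle a,b\rangle-\frac12\|b\|^2$, the contribution of $K$ to $\cQ_\eps(u_\eps)$ has lower limit at least
\begin{equation}\label{bulk}
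-\sum_{i,l}(\beta_i,\alpha_l)\langle f,H_l\phi_i\rangle-\frac12\sum_{i,l}(\beta_i,\beta_l)\langle\phi_i,\phi_l\rangle .
\end{equation}

\noindent\textbf{Step 2: The lower bound near $Z$.}
Take tubes as in (T), so thin that their branches avoid $K$. On each branch, Lemma~\ref{lower} provides a vector $w_\eps=\bar u_\eps+O(\eps)$, which converges weakly to $f$. By Lemma~\ref{discrete}(iii), the contribution of a branch of type $e$ with base $B$ has lower limit at least
\[
\frac{\cH(B)}{2(1+\eta)\vol(Y)}\,\cJ_e(f).
\]
Sum over the branches and let $\eta\to0$. We find that $\liminf\cQ_\eps(u_\eps)$ is at least the sum of \eqref{bulk} and $\sum_ec_e\cJ_e(f)$.

Now let $\beta_i\to\omega_i$ in $L^2$. Since $(\omega_i,\alpha_l)=(\omega_i,\omega_l)=\delta_{il}$, the expression \eqref{bulk} tends to $\sum_i\bigl(-\langle f,H_i\phi_i\rangle-\frac12\|\phi_i\|^2\bigr)$. Its supremum over the $\phi_i$ is $\frac12\sum_i\|H_if\|^2$. This proves (a).

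\smallskip\noindent\textbf{Step 3: The upper bound.}
Since $C_c^\infty(\g)$ is a core, a diagonal argument reduces (b) to the following. Given $f\in C_c^\infty(\g)$ and $0<\eta<1$, we must find $u_\eps\to f$ with $\limsup\cQ_\eps(u_\eps)\le\cQ(f)+C\sqrt\eta$, where $C$ does not depend on $\eta$. Complex-valued $u_\eps$ are allowed, because taking real parts decreases the energy.

Take tubes as in (T). In each tube choose a compactly supported smooth cut-off with values in $[0,1]$, equal to $1$ on a neighbourhood in $M$ of the closure of an open subcube of the base. Choose the subcubes so large that their complement $Z'$ in $Z$ satisfies $\cH(Z')\le2\eta$. Let $\chi$ be the sum of the cut-offs. We form a new partition of unity by lifting each cut-off to the branches of its tube, and multiplying the functions attached to the cells by $1-\chi$. Define $E$, $\alpha_i$ and $\mathbf m_\eps$ with this partition. Then \eqref{expansion} holds, with constants depending on $\eta$. The cohomology class of $\alpha_i$ is unchanged.

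Choose $h_i\in C_c^\infty(Y)$ such that $\alpha_i+dh_i$ is within $\eta$ of $\omega_i$ in $L^2$, and put
\[
u_\eps=Ef_\eps+\eps\sum_ih_i\,E(H_if)_\eps .
\]
By \eqref{expansion}, $u_\eps\to f$ strongly and, on $F$,
\[
\frac1\eps\nabla\bu_\eps=\sum_i(\alpha_i+dh_i)\otimes(H_if)_\eps+\mathbf m_\eps+O\Bigl(\frac{\eps\tau}\sigma\Bigr).
\]
The last term tends to zero in $L^2$, by Lemma~\ref{partition}. The mean square of the first term has a limit, which is at most $\sum_i\|H_if\|^2+C\eta$.

We split $\mathbf m_\eps$ into a sum over branches and a sum over cells. The branches are disjoint. By Lemmas~\ref{local}(iii) and~\ref{discrete}(ii), the mean square of the first sum has upper limit at most $2(1+\eta)\sum_ec_e\cJ_e(f)$. The second sum vanishes where $\chi=1$. For small $r$, the set $\{\chi\ne1,\ \rho\le r\}$ lies within distance $r$ of $Z'$, so it has volume at most $C\eta r^2$ by \eqref{mink}. Lemmas~\ref{local}(iv) and~\ref{discrete} then show that the mean square of the second sum has upper limit at most $C\eta$. Here $C$ is independent of $\eta$, because the cells and their operators $E_V$ are fixed.

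Finally, $\mathbf m_\eps$ is bounded in $L^2$ and tends to zero uniformly on each set $\{\rho\ge r\}$. The first term is dominated by a fixed $L^2$ function. Their scalar product therefore tends to zero, and $\limsup\cQ_\eps(u_\eps)\le\cQ(f)+C\sqrt\eta$.
\end{proof}

\subsection{The local limit theorem}

For $g=\sum_kg_k$ with $g_k\in\g_k$, put $|g|=\max_k\|g_k\|^{1/k}$, so that $|\delta_\eps g|=\eps|g|$. Lemmas~\ref{pseudo} and~\ref{nash} of the appendix, together with Theorem~\ref{comparison}, give
\begin{equation}\label{inputs}
\|R_\lambda v-v\|\le C(1+|\lambda|)\,\cD(v)^{1/2},\qquad\sup_{x\in\hat U}\hat p_t(x,x)\le Ct^{-Q/2}\quad(t\ge1).
\end{equation}

\begin{theorem}\label{main}
For $s>0$, the variable $\Xi(s)$ has a bounded continuous density $q_s$ with $q_s(0)>0$, and the following hold as $t\to\infty$.
\begin{enumerate}
\item[(i)] For every compact $K\subset\hat U$,
\[
\sup_{x,y\in K}\ \sup_{\lambda\in\Lambda}\Bigl|\vol(Y)\,t^{Q/2}\,\hat p_t(x,\lambda y)-q_1\bigl(\delta_{1/\sqrt t}\,\lambda\bigr)\Bigr|\longrightarrow0 .
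\]
\item[(ii)] For every $\Lambda$-equivariant Borel map $\Psi:\hat U\to G$ and every starting point, the process $\bigl(\delta_{1/\sqrt t}\,\Psi(\hat X(st))\bigr)_{s>0}$ converges to $\Xi$ in finite-dimensional distributions.
\end{enumerate}
\end{theorem}

\begin{proof}
Put $\eps=t^{-1/2}$. The kernel of $P_s^\eps$ is $k_s(x,y)=\eps^{-Q}\vol(Y)\,\hat p_{s/\eps^2}(x,y)$. Fix $s>0$ and let $\eps$ be small. Norms of functions on $\hat U$ are taken in $L^2(\g)$. By \eqref{inputs},
\begin{equation}\label{L2}
\|k_s(x,\cdot)\|^2=k_{2s}(x,x)\le C\qquad\text{for all }x\in\hat U .
\end{equation}

\noindent\textbf{Step 1: Equicontinuity.}
Let $u_z=k_s(z,\cdot)=P^\eps_{s/2}k_{s/2}(z,\cdot)$. By \eqref{L2} and the spectral theorem, $\|\nabla u_z\|+\|\Delta^mu_z\|\le C\eps$, uniformly in $z\in\hat U$. For a compact neighbourhood $K'$ of $K$ we have the elliptic estimate $\sup_K|h|^2\le C\int_{K'}(|h|^2+|\Delta^mh|^2)$. Apply it to each coordinate of $\bu_z-\bar u_z$ and use \eqref{poincare}. This gives
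\[
\sup_{x\in K}\|\bu_z(x)-\bar u_z\|_\eps\le C_K\eps .
\]
By \eqref{inputs} and Lemma~\ref{lower}, we also have $\|R_\lambda\bar u_z-\bar u_z\|_\eps\le C\eps(1+|\lambda|)$. The kernel is symmetric and $\Lambda$-invariant. Therefore, for $x,y\in K$,
\begin{equation}\label{equi}
\|k_s(\lambda y,\cdot)-k_s(x,\cdot)\|=\Bigl(\fint_F\|\bu_z(\lambda y)-\bu_z(x)\|_\eps^2\,dz\Bigr)^{1/2}\le C_K\eps+C|\delta_\eps\lambda| ,
\end{equation}
where $C$ does not depend on $K$.

\smallskip\noindent\textbf{Step 2: Convergence in $L^2$.}
Let $\phi$ be a smooth probability density on $\g$, supported in $\{|g|\le r\}$. Then
\[
P_s^\eps\phi_\eps=\eps^Q\sum_\lambda\phi(\delta_\eps\lambda)\fint_Fk_s(\lambda y,\cdot)\,dy,\qquad\eps^Q\sum_\lambda\phi(\delta_\eps\lambda)\longrightarrow1 .
\]
We use \eqref{equi} for $y$ in a large relatively compact part of $F$, and \eqref{L2} on the rest, whose measure is arbitrarily small. Since $P_s^\eps\phi_\eps\to P_s\phi$ by Proposition~\ref{mosco}, we get
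\[
\limsup_{\eps\to0}\ \sup_{x\in K}\|k_s(x,\cdot)-P_s\phi\|\le Cr .
\]
It follows that $P_s\phi$ has a limit $q_s$ in $L^2$ as $r\to0$, and that
\begin{equation}\label{L2conv}
k_s(x,\cdot)\longrightarrow q_s\quad\text{in }L^2(\g),\text{ uniformly in }x\in K .
\end{equation}
As $r\to0$, the functions $P_s\phi$ also converge vaguely to the law of $\Xi(s)$. So this law has density $q_s$. Being the convolution square of the symmetric $L^2$ function $q_{s/2}$, it is bounded and continuous, and $q_s(0)=\|q_{s/2}\|^2>0$.

\smallskip\noindent\textbf{Step 3: Proof of (i).}
Put $a=\delta_\eps\lambda$. Under our identification, $\lambda$ acts by $g\mapsto a*_\eps g$. The semigroup property and \eqref{L2conv} give, uniformly in $x,y\in K$ and $\lambda\in\Lambda$,
\[
k_1(x,\lambda y)=\int_{\g}q_{1/2}(g)\,q_{1/2}\bigl((-a)*_\eps g\bigr)\,dg+o(1).
\]
We may replace $*_\eps$ by $*$ with an error $o(1)$ that is uniform in $a$. Indeed, for a continuous compactly supported function in place of $q_{1/2}$, only bounded $a$ contribute and the claim follows from uniform continuity. The general case follows by approximation in $L^2$. The resulting integral is $q_1(a)$.

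\smallskip\noindent\textbf{Step 4: Proof of (ii).}
Let $0<s_1<\dots<s_n$ and $f^1,\dots,f^n\in C_c^\infty(\g)$. By the Markov property,
\[
\mathbb E_x\prod_{l=1}^nf^l\bigl(\delta_\eps\kappa(\hat X(s_lt))\bigr)=\Bigl\langle k_{s_1}(x,\cdot),\,f^1_\eps P^\eps_{s_2-s_1}\bigl(f^2_\eps\cdots P^\eps_{s_n-s_{n-1}}f^n_\eps\bigr)\Bigr\rangle .
\]
By \eqref{L2conv} and Proposition~\ref{mosco}, this tends to $\mathbb E\prod_lf^l(\Xi(s_l))$. The limit is a probability law, so (ii) holds for $\Psi=\kappa$. In general $\kappa^{-1}\Psi$ is a function on $Y$. The projection of $\hat X(t)$ to $Y$ has a density bounded uniformly in $t\ge1$, so the variables $(\kappa^{-1}\Psi)(\hat X(t))$ are tight. Their images under $\delta_\eps$ tend to zero in probability, and (ii) follows.
\end{proof}

\begin{remark}
Let $Z$ be an analytic knot of length $\ell$ in $S^3$, with any metric, and let $\Gamma=\Z$ be given by the linking number. Then $Q=2$, and Theorem~\ref{main} gives $\hat p_t(x,x)\sim2/(\pi\ell t)$. Only the length of the knot appears in the leading term.
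\end{remark}

\subsection{Decay and recurrence}

We return to an arbitrary group $\Gamma$.

\begin{corollary}\label{type}
If $\Gamma$ is virtually nilpotent, then $t^{Q/2}\hat p_t(x,x)$ has a finite positive limit independent of $x$, where $Q=0$ for finite $\Gamma$. Otherwise $\hat p_t(x,x)$ decays faster than every power of $t$. The process $\hat X$ is recurrent if and only if $\Gamma$ is finite, or virtually $\Z$, or virtually $\Z^2$ with all meridians of finite order.
\end{corollary}

\begin{proof}
If $\Gamma$ is finite, then $\hat U$ has finite volume and $\hat X$ is conservative, so $\hat p_t(x,x)\to1/\vol(\hat U)$. The infinite virtually nilpotent case is Theorem~\ref{main}(i). If $\Gamma$ is not virtually nilpotent, then for every $n$ its word balls of radius $R$ have at least $c_nR^n$ elements \cite{Gromov,DW}. Lemma~\ref{nash}, applied to the word length, and Theorem~\ref{comparison} give the decay.

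Recurrence is equivalent to $\int_1^\infty\hat p_t(x,x)\,dt=\infty$. It therefore holds exactly when $\Gamma$ is virtually nilpotent and $Q\le2$. For infinite $\Gamma$ this forces $\dim G\le2$, so $G$ is abelian and $Q=\dim G+\dim W_2$. If $\dim G=1$, then $Q\le2$ always. If $\dim G=2$, then $Q=2$ exactly when all the $\lambda_e$ are trivial, that is, when all meridians have finite order.
\end{proof}

\section{Windings and stochastic areas on K\"ahler manifolds}

In this section $(M,\omega)$ is a compact K\"ahler manifold of complex dimension $n$, with volume form $\omega^n/n!$. The set $Z$ is a divisor, with irreducible components $D_j$. These correspond to the components of $Z_{\rm reg}$. For $\Lambda=\Gamma$, Wirtinger's formula turns \eqref{ce} into
\begin{equation}\label{wirtinger}
c_j=\frac n2\,\frac{\int_{D_j}\omega^{n-1}}{\int_M\omega^n}.
\end{equation}
Our main results here are Theorems~\ref{weights} and~\ref{area}.

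\subsection{Brownian scaling and the weight filtration}

Let $\Gamma_r$ be the largest torsion-free $r$-step nilpotent quotient of $\pi_1(U)$. When $M$ is projective, its Lie algebra $\g$ carries a mixed Hodge structure, by Morgan \cite{Morgan} and Hain \cite{Hain}. The bracket and the abelianization $\g\to H_1(U)$ are morphisms of mixed Hodge structures. We write $\mathsf W$ for the weight filtration.

\begin{theorem}\label{weights}
For $\Gamma$ torsion-free and nilpotent, the process $\Xi$ and the limit of $t^{Q/2}\hat p_t(x,x)$ depend on the metric only through $[\omega]$. If $M$ is projective and $\Gamma=\Gamma_r$, then $W_k=\mathsf W_{-k}\,\g$. In particular,
\[
\hat p_t(x,x)\sim C\,t^{-\frac12\sum_kk\dim\mathrm{Gr}^{\mathsf W}_{-k}\g},\qquad C>0 .
\]
For $r=1$ the decay exponent is $b_1(U)-\frac12b_1(M)$.
\end{theorem}

\begin{proof}
The filtration and the $N_j$ are topological, while $\vol(M)$ and \eqref{wirtinger} are cohomological. By Remark~\ref{harmonic}, each $\omega_\xi$ is the real part of a holomorphic form $\alpha$ determined by $\xi$. Its squared norm is a fixed multiple of $\int_Mi\alpha\wedge\bar\alpha\wedge\omega^{n-1}/\int_M\omega^n$. This proves the first claim.

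The weights of $H_1(U)$ are $-1$ and $-2$. The subspace $\mathsf W_{-2}H_1(U)$ is the kernel of the surjection $H_1(U)\to H_1(M)$, and it is spanned by the meridians. Morphisms of mixed Hodge structures are strict for $\mathsf W$. Hence $\mathsf W_{-1}\g=\g$, and $\mathsf W_{-2}\g$ is spanned by $[\g,\g]$ and the meridians, so that it equals $W_2$. By minimality of $W$, we have $W_k\subset\mathsf W_{-k}\g$ for all $k$. For $k\ge3$, the space $\mathsf W_{-k}\g$ lies in the image of the bracket, and strictness gives
\[
\mathsf W_{-k}\g=\sum_{l=1}^{k-1}[\mathsf W_{-l}\g,\mathsf W_{l-k}\g].
\]
By induction this is contained in $W_k$. The asymptotics follow from Corollary~\ref{type}. For $r=1$ we have $Q=b_1(M)+2(b_1(U)-b_1(M))$.
\end{proof}

\begin{remark}[Brownian braids]
Let $M$ be the $k$-th power of a compact Riemann surface of area $a$, and let $Z$ be the union of the diagonals. Then $X$ consists of $k$ independent Brownian particles, and $\pi_1(U)$ is the pure braid group of the surface. Theorem~\ref{main} gives the limit law of the braid in every torsion-free nilpotent quotient. The jump part of the generator is $-a^{-1}\sum_{i<j}|N_{ij}|$, where $N_{ij}$ is the class of a full twist of the strands $i$ and $j$.
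\end{remark}

\subsection{The stochastic area processes}

Let $s_1,\dots,s_k$ be non-zero meromorphic sections of holomorphic line bundles $L_1,\dots,L_k$ with smooth Hermitian metrics. Write their divisors as $\sum_jm_{lj}D_j$. For $X(0)\in U$, put
\[
\theta_l=2d^c\log\|s_l\|,\qquad\mathcal A_l(t)=\int_{X[0,t]}\theta_l ,
\]
where the integral is taken in the Stratonovich sense. The forms $\theta_l$ need not be closed. If $\Phi=-\log\|s_l\|$ is a K\"ahler potential on $U$, then $-\frac12\mathcal A_l$ is the symplectic area $\int d^c\Phi$, in the convention of \cite{BR}.

\begin{theorem}\label{area}
As $t\to\infty$, in finite-dimensional distributions,
\[
\Bigl(\frac{\mathcal A_l(st)}t\Bigr)_{l\le k,\ s>0}\Longrightarrow\Bigl(\sum_jm_{lj}\,\mathcal C_j(s)\Bigr)_{l\le k,\ s>0},
\]
where the $\mathcal C_j$ are independent Cauchy processes with $\mathbb E\,e^{i\xi\mathcal C_j(s)}=e^{-2\pi c_js|\xi|}$, and $c_j$ is given by \eqref{wirtinger}.
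\end{theorem}

\begin{proof}
Let $M'$ be the fibre product over $M$ of the unit circle bundles of the $L_l$. It is real-analytic, since each circle bundle is the quotient by $\R_{>0}$ of the complement of the zero section. Let $\beta_l$ be the real connection forms of the Chern connections. Equip $M'$ with the metric of $M$ plus $\sum_l\beta_l^2$. Then $M'\to M$ is a Riemannian submersion with totally geodesic fibres, so $X$ is the projection of a Brownian motion $X'$ on $M'$. The form $\beta_l$ is dual to a unit Killing field and is therefore co-closed. Hence $\int_{X'[0,t]}\beta_l$ is a standard real Brownian motion.

Let $Z'$ be the preimage of $Z$. Write a point of $M'\setminus Z'$ as $(e^{-i\phi_l}s_l/\|s_l\|)_l$. The covariant derivative of $s_l/\|s_l\|$ is $i\theta_l\,s_l/\|s_l\|$, so
\[
d\phi_l=\theta_l-\beta_l .
\]
Thus $\mathcal A_l(t)$ differs from the increment of $\phi_l$ along $X'$ by a term of order $\sqrt t$.

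The map $\phi/2\pi:M'\setminus Z'\to\R^k/\Z^k$ defines a $\Z^k$-covering. It is connected, because the map is a diffeomorphism on each fibre. The meridian above $D_j$ is $\pm(m_{lj})_l$. The ratios \eqref{ce} are the same on $M'$ as on $M$. Apply Theorem~\ref{main}(ii), with $\Psi$ the lift of $\phi/2\pi$. After division by $t$, the component of degree one tends to zero. The component of degree two tends to the process with generator $-\sum_jc_j|N_j|$, where $N_j=(m_{lj})_l$. Multiplying by $2\pi$ gives the result.
\end{proof}

\begin{remark}
On $\mathbb{CP}^n$, with lines of area $\pi$, a hyperplane has scale $2\pi c=n$. This is the limit theorem of \cite{BW}. Theorem~\ref{area} applies equally to every generalized flag manifold, of classical or exceptional type, with any K\"ahler metric. Areas attached to distinct Schubert divisors are asymptotically independent.
\end{remark}

\begin{remark}[Bounded symmetric domains]
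Let $\Omega$ be an irreducible bounded symmetric domain of dimension $n$, with the potential $\Phi=-\frac12\log N(z,z)$ of \cite{BR}. Let $f\not\equiv0$ be holomorphic on $\Omega$. Suppose that $|f|e^{-w\Phi}$ is invariant under a torsion-free cocompact lattice, for some $w>0$. Then $f$ is a section of a Hermitian line bundle on the quotient $M$, and the winding of $f(X(t))$ around $0$ equals $\mathcal A(t)+2wS(t)$. Here $S$ is the symplectic area on $\Omega$, which is of order $\sqrt t$ by \cite{BR}. Since $\Delta\Phi=2n$, the Poincar\'e--Lelong formula gives $\pi\sum_jm_j\mathcal H^{2n-2}(D_j)=nw\vol(M)$. So the winding, divided by $t$, tends to a Cauchy law of scale $nw$, for every starting point where $f\ne0$.
\end{remark}

\subsection{The formulas of L\'evy and Spitzer combined}

The simplest non-abelian case already concerns planar Brownian motion.

\begin{corollary}\label{lattice}
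Let $I_t$ be the sum of the winding numbers, around all points of $\Z^2$, of a planar Brownian loop of duration $t$ rooted outside $\Z^2$. As $t\to\infty$, uniformly in $k\in\Z$,
\[
t\,\mathbb P(I_t=k)=\frac\pi2\Bigl(\frac1{(\pi k/t)^2}-\frac1{\sinh^2(\pi k/t)}\Bigr)+o(1),
\]
where the right side is extended by continuity at $k=0$. In particular $\mathbb P(I_t=0)\sim\pi/(6t)$.
\end{corollary}

\begin{proof}
Take $M=\R^2/\Z^2$, $Z=\{0\}$ and $\Gamma=\Gamma_2$, the discrete Heisenberg group. The meridian $\mu$ is the commutator of the two generators, and it generates the centre. A planar loop with total winding number $k$ has class $\mu^k$. Hence $\mathbb P(I_t=k)=2\pi t\,\hat p_t(x,\mu^kx)$.

Here $Q=4$, $N=[H_1,H_2]$ and $c=\frac12$. Thus $\Xi=(B,S+\mathcal C)$, where $S$ is the L\'evy area of a planar Brownian motion $B$ and $\mathcal C$ is an independent Cauchy process of scale $\frac12$. By \eqref{levy},
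\begin{align*}
q_1(uN)&=\frac1{4\pi^2}\int_\R e^{-iu\xi}\,\frac{\xi/2}{\sinh(\xi/2)}\,e^{-|\xi|/2}\,d\xi\\
&=\frac1{2\pi^2}\int_0^\infty\frac{\xi\cos u\xi}{e^\xi-1}\,d\xi=\frac14\Bigl(\frac1{\pi^2u^2}-\frac1{\sinh^2\pi u}\Bigr).
\end{align*}
The result follows from Theorem~\ref{main}(i).
\end{proof}

\appendix

\section{Auxiliary estimates on nilpotent groups}

We prove the two estimates used in \eqref{inputs}. The first is the analogue for $\cD$ of an inequality in \cite{SCZ}. The second is Nash's argument, as in \cite{VSC}.

\begin{lemma}\label{pseudo}
In the setting of Section~4, $\|R_\lambda v-v\|\le C(1+|\lambda|)\,\cD(v)^{1/2}$ for all $\lambda\in\Lambda$ and $v\in\ell^2(\Lambda)$. Moreover $\#\{\lambda:|\lambda|\le R\}\ge cR^Q$ for $R\ge1$.
\end{lemma}

\begin{proof}
The second claim follows from the convergence of the Riemann sums $\eps^Q\sum_\lambda\phi(\delta_\eps\lambda)$ to $\int\phi$.

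For the first, let $\ell(\lambda)=\sup\{\|R_\lambda v-v\|:\cD(v)\le1\}$. This function is symmetric and subadditive. Let $g$ be a letter of weight $w\in\{1,2\}$. Then
\begin{equation}\label{powers}
\ell(g^n)+|g^n|\le C|n|^{1/w},\qquad n\in\Z .
\end{equation}
For $w=2$ this uses $|e^{ina}-1|^2\le2|n||a|$ and $g\in W_2$. Since $*_\eps$ is polynomial, we also have $|gh|\le C(1+|g|+|h|)$ on $G$.

The subspaces $W_k$ are rational. So, with $\Lambda_k=\Lambda\cap W_k$, the quotient $\Lambda_k/\Lambda_{k+1}$ is a lattice in $\g_k$ \cite[Chapter~5]{CG}. We prove that $\ell(\lambda)\le C(1+|\lambda|)$ on $\Lambda_k$ by downward induction. For large $k$ the group $\Lambda_k$ is trivial.

Consider the finitely many iterated group commutators $b=[g_1,[g_2,\dots,g_p]]$, $p\ge1$, of letters whose weights satisfy $w_1+\dots+w_p=k$. Their classes span $\g_k$, so they generate a subgroup of finite index in $\Lambda_k/\Lambda_{k+1}$. Let $\lambda\in\Lambda_k$ and $R=\lceil2+|\lambda|\rceil$. Modulo $\Lambda_{k+1}$, the element $\lambda$ is a product of an element of a fixed finite set and of boundedly many powers $b^n$ with $|n|\le CR^k$.

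By expansion in base $R$, such an integer $n$ is a sum of $k$ products $n_1\cdots n_p$ with $|n_i|\le CR^{w_i}$. Moreover,
\[
b^{\,n_1\cdots n_p}\equiv[g_1^{n_1},[g_2^{n_2},\dots,g_p^{n_p}]]\pmod{\Lambda_{k+1}} .
\]
By \eqref{powers}, there is thus an element $\lambda'\equiv\lambda\pmod{\Lambda_{k+1}}$ with $\ell(\lambda')+|\lambda'|\le CR$. Then $\lambda'^{-1}\lambda\in\Lambda_{k+1}$ and $|\lambda'^{-1}\lambda|\le CR$. The induction hypothesis gives $\ell(\lambda)\le\ell(\lambda')+\ell(\lambda'^{-1}\lambda)\le CR$.
\end{proof}

\begin{lemma}\label{nash}
Let $\Lambda$ be as in Section~3. Suppose that a function $|\cdot|$ on $\Lambda$ with finite sublevel sets and a number $Q>0$ satisfy the two conclusions of Lemma~\ref{pseudo}. Then $\nu(t)\le Ct^{-Q/2}$.
\end{lemma}

\begin{proof}
Compare $v$ with the mean of $R_\lambda v$ over $|\lambda|\le R$. For $R\ge1$ this gives
\[
\|v\|^2\le CR^2\,\cD(v)+CR^{-Q}\|v\|_{\ell^1}^2 ,
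\]
where we may assume $C\ge1$. For $v=e^{-tL/2}\mathbf 1_{\{1\}}$ it reads $\nu(t)\le-CR^2\nu'(t)+CR^{-Q}$. Choosing $R=(2C/\nu(t))^{1/Q}$, we obtain $-\nu'\ge c\,\nu^{1+2/Q}$. Integration gives the claim.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{Alex} G. Alexopoulos, Random walks on discrete groups of polynomial volume growth, \emph{Ann. Probab.} 30 (2002).
\bibitem{BDKW} F. Baudoin, N. Demni, T. Kuijper and J. Wang, Brownian motion and stochastic areas on complex full flag manifolds, arXiv:2504.09124.
\bibitem{BDW} F. Baudoin, N. Demni and J. Wang, \emph{Stochastic Areas, Horizontal Brownian Motions, and Hypoelliptic Heat Kernels}, EMS Press, 2024.
\bibitem{BR} F. Baudoin and A. Reber, Geometric functionals of Brownian motion on Hermitian symmetric spaces of non-compact type, arXiv:2605.28377.
\bibitem{BW} F. Baudoin and J. Wang, Stochastic areas, winding numbers and Hopf fibrations, \emph{Probab. Theory Related Fields} 169 (2017).
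\bibitem{BM} E. Bierstone and P. Milman, Semianalytic and subanalytic sets, \emph{Publ. Math. IH\'ES} 67 (1988).
\bibitem{CKSWZ} Z.-Q. Chen, T. Kumagai, L. Saloff-Coste, J. Wang and T. Zheng, Limit theorems for some long range random walks on torsion free nilpotent groups, arXiv:2207.11371.
\bibitem{CG} L. Corwin and F. Greenleaf, \emph{Representations of Nilpotent Lie Groups and their Applications, Part I}, Cambridge University Press, 1990.
\bibitem{DW} L. van den Dries and A. Wilkie, Gromov's theorem on groups of polynomial growth and elementary logic, \emph{J. Algebra} 89 (1984).
\bibitem{Federer} H. Federer, \emph{Geometric Measure Theory}, Springer, 1969.
\bibitem{Franchi} J. Franchi, Th\'eor\`eme des r\'esidus asymptotique pour le mouvement brownien sur une surface riemannienne compacte, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 27 (1991).
\bibitem{Franchi3} J. Franchi, Enroulements asymptotiques du mouvement brownien autour de lacets dans une vari\'et\'e riemannienne compacte de dimension 3, \emph{Ast\'erisque} 236 (1996).
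\bibitem{FL} J. Franchi and Y. Le Jan, Brownian charges around loops, \emph{Probab. Theory Related Fields} 104 (1996).
\bibitem{GI} X. Geng and G. Iyer, Long time asymptotics of heat kernels and Brownian winding numbers on manifolds with boundary, \emph{ALEA} 18 (2021).
\bibitem{Gromov} M. Gromov, Groups of polynomial growth and expanding maps, \emph{Publ. Math. IH\'ES} 53 (1981).
\bibitem{GS} M. Gromov and M. Shubin, Von Neumann spectra near zero, \emph{Geom. Funct. Anal.} 1 (1991).
\bibitem{GL} Y. Guivarc'h and Y. Le Jan, Asymptotic winding of the geodesic flow on modular surfaces and continued fractions, \emph{Ann. Sci. \'Ecole Norm. Sup.} 26 (1993).
\bibitem{Hain} R. Hain, The de Rham homotopy theory of complex algebraic varieties I, \emph{K-Theory} 1 (1987).
\bibitem{Hironaka} H. Hironaka, Triangulations of algebraic sets, \emph{Proc. Sympos. Pure Math.} 29 (1975).
\bibitem{Katsuda} A. Katsuda, An extension of the Floquet--Bloch theory to nilpotent groups and its applications, arXiv:2509.16848.
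\bibitem{Katsuda2} A. Katsuda, Heat kernel and closed geodesic asymptotics for nilpotent coverings, arXiv:2607.13890.
\bibitem{KS} M. Kotani and T. Sunada, Albanese maps and off diagonal long time asymptotics for the heat kernel, \emph{Comm. Math. Phys.} 209 (2000).
\bibitem{Kuijper} T. Kuijper, Brownian motion and stochastic areas on complex partial flag manifolds with blocks of equal size, arXiv:2511.06047.
\bibitem{Kurdyka} K. Kurdyka, On a subanalytic stratification satisfying a Whitney property with exponent 1, \emph{Lecture Notes in Math.} 1524, Springer, 1992.
\bibitem{Levy} P. L\'evy, Wiener's random function, and other Laplacian random functions, \emph{Proc. Second Berkeley Symposium}, 1951.
\bibitem{Luck} W. L\"uck, \emph{$L^2$-Invariants: Theory and Applications to Geometry and K-Theory}, Springer, 2002.
\bibitem{LM} T. Lyons and H. McKean, Winding of the plane Brownian motion, \emph{Adv. Math.} 51 (1984).
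\bibitem{MS} H. McKean and D. Sullivan, Brownian motion and harmonic functions on the class surface of the thrice punctured sphere, \emph{Adv. Math.} 51 (1984).
\bibitem{Morgan} J. Morgan, The algebraic topology of smooth algebraic varieties, \emph{Publ. Math. IH\'ES} 48 (1978).
\bibitem{Mosco} U. Mosco, Composite media and asymptotic Dirichlet forms, \emph{J. Funct. Anal.} 123 (1994).
\bibitem{Parusinski} A. Parusi\'nski, Regular covers of open relatively compact subanalytic sets, \emph{Ast\'erisque} 383 (2016); arXiv:1405.1845.
\bibitem{PY} J. Pitman and M. Yor, Asymptotic laws of planar Brownian motion, \emph{Ann. Probab.} 14 (1986).
\bibitem{PSC} C. Pittet and L. Saloff-Coste, On the stability of the behavior of random walks on groups, \emph{J. Geom. Anal.} 10 (2000).
\bibitem{SCZ} L. Saloff-Coste and T. Zheng, Random walks on nilpotent groups driven by measures supported on powers of generators, \emph{Groups Geom. Dyn.} 9 (2015).
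\bibitem{Sauzedde} I. Sauzedde, L\'evy area without approximation, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 58 (2022).
\bibitem{Spitzer} F. Spitzer, Some theorems concerning 2-dimensional Brownian motion, \emph{Trans. Amer. Math. Soc.} 87 (1958).
\bibitem{VSC} N. Varopoulos, L. Saloff-Coste and T. Coulhon, \emph{Analysis and Geometry on Groups}, Cambridge University Press, 1992.
\bibitem{Watanabe} S. Watanabe, Asymptotic windings of Brownian motion paths on Riemann surfaces, \emph{Acta Appl. Math.} 63 (2000).
\end{thebibliography}

\end{document}
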